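\documentclass[aps,groupedaddress,floatfix]{revtex4}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\M}{{\cal M}}
\newcommand{\K}{{\cal K}}

\begin{document}

\title{Cubic replica law for (1+1) directed polymers with correlated
random potential, down to zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The replica partition function $\overline{Z^{N}}$ of a (1+1) directed polymer in a Gaussian
potential of strength $u$ and finite correlation length $R$ is estimated for real $N$,
without any ansatz or analytic continuation. At every temperature $T>0$ and for $0\le N\le1$,
the nonlinear part of its growth rate is proved to be of order $N^{3}$. Kardar's value for the
$\delta$-correlated potential is an exact upper bound, and it is attained asymptotically at
$T\gg T_{*}\sim(uR)^{1/3}$. Matching estimates at finite length $t$ show that the left tail of
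the free energy distribution has the Tracy--Widom exponent $3/2$, for deviations ranging from
order $t^{1/3}$ to order $t$. Up to powers of $\ln t$ these estimates are uniform down to $T=0$,
where the scale of the fluctuations is $(u^{2}/R)^{2/9}\,t^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

We consider an elastic string $\phi(\tau)$, $0\le\tau\le t$, with the energy
\begin{equation}
\label{model}
H[\phi,V]=\int_{0}^{t}d\tau\,\Bigl\{\frac12\bigl[\partial_{\tau}\phi\bigr]^{2}+V(\phi(\tau),\tau)\Bigr\},
\end{equation}
where $V$ is a centered Gaussian potential with the covariance
\begin{equation}
\label{cov}
\overline{V(\phi,\tau)V(\phi',\tau')}=\frac{u}{\sqrt{2\pi}\,R}\,\delta(\tau-\tau')\,
U\Bigl(\frac{\phi-\phi'}{R}\Bigr),\qquad U(x)=e^{-x^{2}/2}.
\end{equation}
The ends are pinned, $\phi(0)=\phi(t)=0$. We write $Z=e^{-F/T}$ for the partition function.
At $T=0$ the free energy $F$ is the ground state energy.

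The case $R=0$ is solvable. Kardar \cite{kardar} found that the part of
$t^{-1}\ln\overline{Z^{N}}$ which is nonlinear in $N$ tends to $u^{2}N^{3}/24T^{5}$.
Das and Tsai \cite{dastsai} proved this for all real $N>0$. The fluctuations of $F$ are of order
$(u/T)^{2/3}t^{1/3}$ \cite{bqs} and obey the Tracy--Widom law \cite{tw}. The amplitude diverges
as $T\to0$, so the zero temperature limit requires $R>0$.

For $R>0$ neither a Bethe ansatz nor an explicit stationary measure is available.
Dotsenko \cite{dotsenko}, developing his work with Korshunov \cite{kd}, argued from a one-step
replica symmetry breaking ansatz that the amplitude saturates below $T_{*}\sim(uR)^{1/3}$
(see also \cite{alg}). That argument \emph{assumes} that the nontrivial factor of $\overline{Z^{N}}$
depends on $N$ and $t$ through $Nt^{1/3}$, as it does for $R=0$. Kolokolov and Korshunov \cite{kk}
predicted, by an optimal fluctuation argument, that the left tail of $F$ keeps the exponent $3/2$.
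The rigorous results known to us are much weaker. They include Gaussian concentration of $F$ on the
scale $t^{1/2}$ \cite{rt}, and the bounds $3/5$ and $3/4$ on the wandering exponent in models of this
type \cite{btv,mejane}. The zero temperature limit of a discrete time version was constructed in
\cite{bl}, without the order of the fluctuations.

Here the cubic law and the tail exponent are proved for the model (\ref{model})--(\ref{cov}) itself.
As in \cite{dotsenko}, we measure $\phi$ in units of $R$, and energy and time in units of
\begin{equation}
T_{*}=\bigl(uR/\sqrt{2\pi}\bigr)^{1/3},\qquad \tau_{*}=\bigl(\sqrt{2\pi}\,R^{5}/u\bigr)^{1/3}.
\end{equation}
The covariance then becomes $\delta(\tau-\tau')U(\phi-\phi')$. Put $\xi=\overline F-F$,
$\lambda=N/T$, and
\begin{equation}
\M(\lambda)=\ln\overline{Z^{N}}-N\,\overline{\ln Z}=\ln\overline{e^{\lambda\xi}},\qquad
\chi_{+}(T)=\frac{\sqrt{2\pi}}{T},\qquad \chi_{-}(T)=\frac{\sqrt{2\pi}}{T+6T^{-1/2}} .
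\end{equation}
The letters $c,C$ denote positive numerical constants, which may change from line to line.
Constants $C_{T}$ may depend on $T$.

\medskip
\noindent{\bf Theorem 1.} {\it For every $T>0$, $0\le N\le1$ and $t\ge C_{T}$,}
\begin{equation}
\label{thm1}
\frac{1}{24}\chi_{-}^{2}\lambda^{3}t-\frac12\chi_{-}\lambda^{2}\;\le\;\M(\lambda)\;\le\;
\frac{1}{24}\chi_{+}^{2}\lambda^{3}t+C_{T}\,\lambda\,t^{1/3}\ln t .
\end{equation}

In the original units $\chi_{+}=u/T$, so the leading term on the right is Kardar's expression.
Moreover $\chi_{+}/\chi_{-}=1+6(T_{*}/T)^{3/2}$. The two bounds therefore merge at high
temperature, even though the limit $t\to\infty$ is taken first.

The second result includes $T=0$. Define
\begin{equation}
\label{scales}
T_{t}=\max\{T,(\ln t)^{-2}\},\qquad \sigma_{\pm}=\bigl[\chi_{\pm}(T_{t})^{2}\,t\bigr]^{1/3},\qquad
\lambda_{0}=\frac{1}{2\max\{1,T\}} .
\end{equation}

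\noindent{\bf Theorem 2.} {\it For every $T\ge0$ and $t\ge C\max\{1,T^{5}\}$,}
\begin{align}
\label{thm2a}
&\M(\lambda)\le C\bigl[(\lambda\sigma_{+})^{2}+(\lambda\sigma_{+})^{3}\bigr]
&&(0\le\lambda\le\lambda_{0}),\\
\label{thm2b}
&\M(\lambda)\ge c\,(\lambda\sigma_{-})^{3}
&&(1/\sigma_{-}\le\lambda\le\lambda_{0}),\\
\label{thm2c}
&c\,\sigma_{-}^{2}\le\overline{\xi^{2}}\le C\sigma_{+}^{2}.
\end{align}
{\it For $\sigma_{-}\le y\le c\lambda_{0}^{2}\sigma_{-}^{3}$,}
\begin{equation}
\label{thm2d}
\exp\Bigl\{-C\Bigl(\frac{\sigma_{+}}{\sigma_{-}}\Bigr)^{3}\Bigl(\frac{y}{\sigma_{-}}\Bigr)^{3/2}\Bigr\}
\le{\rm Prob}\bigl(F\le\overline F-y\bigr)\le
2\exp\Bigl\{-c\Bigl(\frac{y}{\sigma_{+}}\Bigr)^{3/2}\Bigr\}.
\end{equation}

At any fixed $T>0$ we have $T_{t}=T$ for large $t$. The upper and lower bounds then differ only in
their constants, and (\ref{thm2d}) covers deviations from order $t^{1/3}$ to order $t$.
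In the original units, both $\sigma_{\pm}$ are of order $(u/T)^{2/3}t^{1/3}$ for $T\ge T_{*}$.
Uniformly in $0\le T\le T_{*}$,
\begin{equation}
\label{sat}
c\,\bigl[\ln(t/\tau_{*})\bigr]^{-2/3}\le\frac{\sigma_{\pm}}{(u^{2}/R)^{2/9}\,t^{1/3}}
\le C\,\bigl[\ln(t/\tau_{*})\bigr]^{4/3}.
\end{equation}
This is the predicted saturation, up to logarithms. (The power of $u^{2}/R$ is printed as $1/9$ in
\cite{dotsenko}. The value $2/9$ is that of $T_{*}\tau_{*}^{-1/3}$, and it agrees with \cite{kk}.)

Our starting point is the method by which Gu and Quastel \cite{gq} derived the invariant measure of
the KPZ equation. They integrate by parts in the disorder, apply It\^o's formula to the distance
between two polymers, and exchange the polymers at their first meeting. This leaves a remainder, which
they show to vanish as $R\to0$. The new observation, made in Section II, is that at finite $R$ the
remainder has a definite sign, because a certain two-time correlation function is convex.
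Theorem 1 is derived from this convexity in Section III, and Theorem 2 in Section IV.

\section{Replica formalism}

Until the end of Section IV we take $T>0$. We replace $V$ by $-V$, which has the same law.
Let $Z(s,y;t,x)$ be the partition function of the paths going from $y$ at time $s$ to $x$ at time $t$.
It is the heat kernel times the Brownian bridge average of $\exp\{T^{-1}\int V\,d\tau\}$. Put
$h_{t}(x)=T\ln Z(0,0;t,x)$, so that $F=-h_{t}(0)$. At fixed $T$ and $t$, the quantities $Z$, $1/Z$ and
the spatial derivatives of $Z$ have finite moments of all orders. This justifies the differentiations
and integrations by parts below. We use three standard facts.

(i) {\it Statistical tilt symmetry} \cite{sts}. For nonrandom $\eta(\tau)$, the potential
$V(\phi+\eta(\tau),\tau)$ has the same law as $V$. The quantity
\begin{equation}
A(x)=h_{t}(x)+x^{2}/2t
\end{equation}
equals $h_{t}(0)$ computed in the potential shifted by $\eta=x\tau/t$. Hence $A$ is stationary and
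reflection symmetric in law. It is also mixing, since the covariance between the shifted and the
original Gaussian potentials vanishes as $x\to\infty$.

(ii) {\it Markov property.} In a fixed potential, the polymer read from time $t$ down to time $0$ is a
diffusion with drift $h_{s}'(\phi)$ and variance $T$ per unit time. Its transition law does not depend
on the end point. Two independent polymers can therefore be exchanged below a meeting time without
changing their joint law. The same exchange shows that $Z(s,y;t,x)/Z(s,y;t,0)$ is nondecreasing in $y$
for $x>0$ \cite{km}.

(iii) {\it Gaussian concentration.} Let $E_{I}$ be the average over the potential in a time interval $I$
of length $m$. Let $f$ be $T$ times the logarithm of a partition function. Since $U(0)=1$, $f$ is a
$\sqrt m$-Lipschitz function of the underlying white noise in $I$. Thus
$E_{I}\,e^{\mu(f-E_{I}f)}\le e^{\mu^{2}m/2}$ for all real $\mu$.

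\medskip
{\bf Two replicas.}
Take independent polymers $\phi^{a}$ and $\phi^{b}$ in the same potential, ending at time $t$ at the
points $0$ and $x>0$. Thermal averages are denoted by $\langle\cdots\rangle$. Put $h_{a}=h_{t}(0)$,
$h_{b}=h_{t}(x)$ and $r_{s}=\phi^{b}_{s}-\phi^{a}_{s}$.

The remaining replicas are represented by a weight $G(h_{a},h_{b})>0$ with bounded logarithmic
derivatives:
\begin{equation}
\E[\cdots]=\overline{G\,(\cdots)}\,\big/\,\overline G,\qquad
\lambda_{a}=\partial\ln G/\partial h_{a},\qquad \lambda_{b}=\partial\ln G/\partial h_{b}.
\end{equation}
We write $\Pp$ for the probability associated with $\E\langle\cdots\rangle$. A weight is called
\emph{attractive} if $\lambda_{a},\lambda_{b}\le1/T$ and $\lambda_{a}+\lambda_{b}\ge0$. The main
examples are
\begin{equation}
\label{weights}
G=e^{\lambda h_{a}}=Z^{N}\qquad\text{and}\qquad G=e^{\lambda(h_{a}-h_{b})},\qquad 0\le\lambda\le1/T .
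\end{equation}

Going down from time $t$, let $\hat r_{s}\ge0$ equal $r_{s}$ until the polymers first meet, and let it
be zero from then on. By (ii), for even $w$, odd $\psi$ and $\tau\le s$,
\begin{equation}
\label{refl}
\langle w(r_{s})\psi(r_{\tau})\rangle=\langle w(\hat r_{s})\psi(\hat r_{\tau})\rangle .
\end{equation}
Let $g(r)=-U'(r)=rU(r)$. The mean force between the two replicas and its time integrals are
\begin{equation}
j_{s}=\E\langle g(r_{s})\rangle,\qquad J_{s}=\int_{s}^{t}j_{\tau}\,d\tau,\qquad J=J_{0},\qquad
\tilde J=\int_{0}^{t}\frac{\tau}{t}\,j_{\tau}\,d\tau=\frac1t\int_{0}^{t}J_{s}\,ds .
\end{equation}
By (\ref{refl}), $0\le j_{s}\le\E\langle\hat r_{s}\rangle$. We call $J$ the impulse.

\medskip
{\bf Convexity.}
Let $w\ge0$ be even, bounded, and nonincreasing on the positive axis. Fix $s<t$ and consider
\begin{equation}
n(\tau)=\E\langle w(r_{s})\,r_{\tau}\rangle\ge0,\qquad 0\le\tau\le s .
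\end{equation}
Shifting one path by a small function supported in $(0,s)$ gives the equation of motion, valid in the
sense of distributions:
\begin{equation}
\label{eom}
n''(\tau)=-\E\bigl\langle w(r_{s})\,[V'(\phi^{b}_{\tau},\tau)-V'(\phi^{a}_{\tau},\tau)]\bigr\rangle .
\end{equation}
We integrate by parts in $V$. The covariance of $V'(y_{2},\tau)-V'(y_{1},\tau)$ with $V(y_{3},\tau')$ is
$\delta(\tau-\tau')\,[\K(y_{1},y_{2},y_{3})-g(y_{2}-y_{1})]$, where
\begin{equation}
\K(y_{1},y_{2},y_{3})=g(y_{2}-y_{1})+g(y_{3}-y_{2})+g(y_{1}-y_{3}).
\end{equation}
This kernel is totally antisymmetric. It is nonnegative for $y_{1}\le y_{2}\le y_{3}$, because
$g(r)/r$ decreases for $r>0$.

The potential enters the average in (\ref{eom}) through the two Boltzmann factors, their normalizations
$e^{-h_{a}/T}$ and $e^{-h_{b}/T}$, and $G$. The Boltzmann factors contribute $-2g(r_{\tau})/T$.
The other factors contribute $\sum_{i=a,b}(\lambda_{i}-1/T)[\K^{i}_{\tau}-g(r_{\tau})]$. Here
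$\K^{i}_{\tau}=\K(\phi^{a}_{\tau},\phi^{b}_{\tau},\tilde\phi^{i}_{\tau})$, and $\tilde\phi^{i}$ is an
independent thermal copy of $\phi^{i}$. Adding these terms,
\begin{equation}
\label{key}
n''(\tau)=\E\Bigl[\sum_{i=a,b}\Bigl(\frac1T-\lambda_{i}\Bigr)\langle w(r_{s})\K^{i}_{\tau}\rangle
+(\lambda_{a}+\lambda_{b})\langle w(r_{s})g(r_{\tau})\rangle\Bigr].
\end{equation}
We claim that, in each realization of the potential,
\begin{equation}
\label{pos}
0\le\langle w(r_{s})\K^{i}_{\tau}\rangle\le2\langle w(r_{s})\,r_{\tau}\rangle .
\end{equation}

For the lower bound, let $\Gamma(y_{1},y_{2},y_{3})$ be the thermal mean of $\K$ at time $\tau$, given that
the three paths are at $y_{1},y_{2},y_{3}$ at time $s$. By (ii), $\Gamma$ is totally antisymmetric, and the
triples of paths which meet between $s$ and $\tau$ cancel. The other triples keep their order.
Hence $\Gamma\ge0$ for $y_{1}<y_{2}<y_{3}$.

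Let $p(y)$ and $\ell(y)p(y)$ be the thermal densities of $\phi^{a}_{s}$ and $\phi^{b}_{s}$. By (ii), $\ell$ is
nondecreasing. Write $p_{k}=p(y_{k})$, $\ell_{k}=\ell(y_{k})$ and $w_{kl}=w(y_{k}-y_{l})$. Summing over the
six orderings of the three points gives
\begin{equation}
\label{three}
\langle w(r_{s})\K^{a}_{\tau}\rangle=\int_{y_{1}<y_{2}<y_{3}}d^{3}y\;p_{1}p_{2}p_{3}\,\Gamma\,
\bigl[(\ell_{2}-\ell_{1})(w_{12}-w_{13})+(\ell_{3}-\ell_{2})(w_{23}-w_{13})\bigr].
\end{equation}
Every factor is nonnegative. The case $i=b$ is the mirror image.

For the upper bound in (\ref{pos}), note that $\K^{i}_{\tau}$ changes sign when $\phi^{a}$ and $\phi^{b}$
are exchanged. Thus only pairs with $\hat r_{\tau}>0$ contribute. For these pairs
$\K^{i}_{\tau}\le2\hat r_{\tau}$, since $|g'|\le1$.

Equations (\ref{refl}), (\ref{key}) and (\ref{pos}) show that \emph{$n(\tau)$ is convex for every
attractive weight}. As $n\ge0$ and $n(0)=0$, it is also nondecreasing.

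For $w=1$ the integral (\ref{three}) vanishes. Therefore, for any weight,
\begin{equation}
\label{mean}
\partial_{\tau}^{2}\,\E\langle r_{\tau}\rangle=\E\bigl[(\lambda_{a}+\lambda_{b})\langle g(r_{\tau})\rangle\bigr].
\end{equation}
In particular $\E\langle\hat r_{\tau}\rangle\le x\tau/t$ for attractive weights.

\medskip
{\bf Balance equation.}
From now on $w=U$, and we write $n_{s}(\tau)$ to show the dependence on $s$. Note that $n_{s}(s)=j_{s}$.
Let $W(r)=\int_{0}^{r}U$, so that $W(\infty)=\sqrt{\pi/2}$. By (ii),
\begin{equation}
\label{slope}
n_{s}'(\tau)=-\E\bigl\langle U(r_{s})\,[h_{\tau}'(\phi^{b}_{\tau})-h_{\tau}'(\phi^{a}_{\tau})]\bigr\rangle ,
\end{equation}
and It\^o's formula gives
\begin{equation}
\label{balance}
\frac{d}{ds}\,\E\langle W(r_{s})\rangle=T\,j_{s}+n_{s}'(s).
\end{equation}
The last term, a left derivative in $\tau$, is the remainder mentioned in the Introduction.
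For attractive weights it is nonnegative. Integrating from $s$ to $t$, we obtain
\begin{equation}
\label{upT}
T\,J_{s}\le\E\langle W(\infty)-W(\hat r_{s})\rangle,\qquad J\le\chi_{+}/2 .
\end{equation}

For a lower bound, consider any weight such that
\begin{equation}
\label{lowcond}
\lambda_{b}=0,\qquad|\lambda_{a}|\le1/T,\qquad \E\langle\hat r_{s}\rangle\le2xs/t\quad(0\le s\le t).
\end{equation}
By (\ref{key}) and (\ref{pos}), $n_{s}''\le\omega^{2}n_{s}$ with $\omega=3T^{-1/2}$. The function
$n_{s}'\sinh\omega\tau-\omega n_{s}\cosh\omega\tau$ thus starts from zero and does not increase. This gives
$n_{s}'(s)\le\omega\coth(\omega s)\,j_{s}\le(\omega+1/s)\,j_{s}$.

Now integrate (\ref{balance}). Use $j_{s}/s\le2x/t$ for $s\le T^{1/2}$, and $j_{s}/s\le T^{-1/2}j_{s}$ for
larger $s$. The result is
\[
W(x)\le(T+4T^{-1/2})J+2T^{1/2}x/t .
\]
Since $W(\infty)=\frac12\chi_{-}(T+6T^{-1/2})$, it follows that
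\begin{equation}
\label{lowT}
J\ge\frac12\chi_{-}-\chi_{-}\,[W(\infty)-W(x)]\qquad\text{for }0<x\le\frac{\chi_{-}t}{2T}.
\end{equation}

\medskip
{\bf Relation to the free energy.}
By (i), $A'(x)=\int_{0}^{t}(\tau/t)\langle V'(\phi^{b}_{\tau},\tau)\rangle\,d\tau$. We integrate by parts again.
The terms containing two copies of $\phi^{b}$ vanish because $g$ is odd, and we are left with
\begin{equation}
\label{ward}
\E A'(x)=-\int_{0}^{t}d\tau\,\frac{\tau}{t}\,\E\bigl[\lambda_{a}\langle g(r_{\tau})\rangle\bigr].
\end{equation}
For the second weight in (\ref{weights}) this reads
\begin{equation}
\label{incr}
\partial_{x}\ln\overline{e^{\lambda[A(0)-A(x)]}}=\lambda^{2}\tilde J .
\end{equation}
Together with (\ref{upT}) and reflection symmetry, it gives
\begin{equation}
\label{incrT}
\overline{e^{\lambda[A(x)-A(0)]}}\le e^{\chi_{+}\lambda^{2}|x|/2},\qquad|\lambda|\le1/T .
\end{equation}

Next, let $G=G(h_{a})$ be increasing, and put $\lambda_{G}=\overline{G'}/\overline G$. Integrate (\ref{ward})
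over $x>0$ and use the mixing of $A$. Also integrate (\ref{mean}) twice, noting that the slope of
$\E\langle r_{\tau}\rangle$ at $\tau=0$ is nonnegative. These two steps yield
\begin{equation}
\label{sumrule}
\frac{\overline{G\,\xi}}{\overline G}=\lambda_{G}\int_{0}^{\infty}\tilde J\,dx,\qquad
\tilde J\ge J-\frac{x}{\lambda_{G}t},
\end{equation}
where $J$ and $\tilde J$ are computed with the weight $G'$. For $G=e^{\lambda h_{a}}$ the weights $G$ and $G'$
are proportional, $\lambda_{G}=\lambda$, and the left side is $\M'(\lambda)$.

\section{Fixed temperature}

The weight $e^{\lambda h_{a}}$ satisfies (\ref{lowcond}). Insert (\ref{lowT}) into (\ref{sumrule}) and keep only
$x\le\lambda\chi_{-}t/2$. Since $\int_{0}^{\infty}[W(\infty)-W(x)]\,dx=1$,
\begin{equation}
\M'(\lambda)\ge\frac18\chi_{-}^{2}\lambda^{2}t-\chi_{-}\lambda .
\end{equation}
Integration in $\lambda$ gives the lower bound in (\ref{thm1}).

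For the upper bound we prove an inequality modeled on the Rains--Emrah--Janjigian--Sepp\"al\"ainen
identity for solvable models \cite{ejs}. Let $B$ be a centered Gaussian function, independent of $V$, with
$B(0)=0$ and $\overline{B'(y)B'(z)}=U(y-z)/T$. With $\Omega(y)=\int_{0}^{y}W$,
\begin{equation}
\label{covB}
T\,\overline{B(y)B(z)}=\Omega(y)+\Omega(z)-\Omega(y-z),\qquad
T\,\overline{B'(y)B(z)}=W(y)-W(y-z).
\end{equation}
In the rest of this section the lower end of the polymers is free, and
\begin{equation}
\label{free}
e^{h_{t}(x)/T}=\int dy\;e^{h_{0}(y)/T}Z(0,y;t,x),\qquad h_{0}(y)=B(y)-\frac{\lambda}{T}\,\Omega(y).
\end{equation}
The weight is $G=e^{\lambda h_{t}(0)}$, and disorder averages include $B$.
Equations (\ref{key}), (\ref{pos}), (\ref{slope}) and (\ref{balance}) are unchanged.

Integration by parts in $B$ has the same form as integration by parts in $V$, with $g$ replaced by $W/T$.
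Indeed, the extra term $W(y)$ in (\ref{covB}) cancels between the Boltzmann factors and their
normalizations. Its contribution through $G$ cancels the drift $-\lambda W(y)/T$ of $h_{0}'$.

Since $W(r)/r$ decreases for $r>0$, the argument (\ref{three}) applies to (\ref{slope}) at $\tau=0$. It gives
$n_{s}'(0)\ge0$. By convexity $n_{s}'(s)\ge0$, so (\ref{balance}) implies
$TJ+\E\langle W(r_{0})\rangle\le W(x)$.

Translating the whole path gives
$h_{t}'(x)=\langle h_{0}'(\phi^{b}_{0})+\int_{0}^{t}V'(\phi^{b}_{\tau},\tau)\,d\tau\rangle$. Integrating by parts in
both $V$ and $B$, we find
\begin{equation}
\E h_{t}'(x)=-\lambda J-\frac{\lambda}{T}\,\E\langle W(r_{0})\rangle\ge-\frac{\lambda}{T}\,W(x).
\end{equation}
Consequently
\begin{equation}
\label{compare}
\E h_{t}(0)\le\E[h_{t}(x)-h_{0}(x)]+\E B(x).
\end{equation}

Let $x\to\infty$. Far to the right, $h_{0}$ has the constant mean slope $-\theta$, where
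$\theta=\lambda\chi_{+}/2$. By mixing and tilt symmetry, the first term in (\ref{compare}) tends to
$e_{t}+\theta^{2}t/2$, where $e_{t}$ is the value of $\overline{h_{t}(0)}$ at $\lambda=0$.
By (\ref{covB}) and one more integration by parts, the second term tends to
$(\lambda/T)\,\E\langle\Omega(\phi^{a}_{0})+W(\infty)\phi^{a}_{0}\rangle$. Here $\E\langle\phi^{a}_{0}\rangle=0$ by
reflection symmetry. Taking into account the dependence of $h_{0}$ on $\lambda$, we get
\begin{equation}
\frac{d}{d\lambda}\ln\overline{e^{\lambda h_{t}(0)}}
=\E h_{t}(0)-\frac{\lambda}{T}\,\E\langle\Omega(\phi^{a}_{0})\rangle\le e_{t}+\frac18\chi_{+}^{2}\lambda^{2}t .
\end{equation}
Therefore
\begin{equation}
\label{ejs}
\ln\overline{e^{\lambda h_{t}(0)}}\le\lambda e_{t}+\frac1{24}\chi_{+}^{2}\lambda^{3}t .
\end{equation}

It remains to return to the pinned polymer. Restrict (\ref{free}) to $0\le y\le1$ and use the concavity of
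the $N$-th power. Since $\overline{e^{\lambda h_{0}(y)}}=1$,
\begin{equation}
\label{back}
\overline{e^{\lambda h_{t}(0)}}\ge e^{-\lambda/2t}\;\overline{Z^{N}} .
\end{equation}
Moreover,
\[
e_{t}+\overline F=T\,\overline{\ln\int dy\;e^{[S(y)-y^{2}/2t]/T}},
\]
where $S$ is the sum of $B$ and an independent copy of $A(y)-A(0)$. By (\ref{incrT}),
$\overline{e^{\nu[S(y)-S(z)]}}\le e^{\chi_{+}\nu^{2}|y-z|}$ for $|\nu|\le1/T$.

Take $\mu=t^{-1/3}\le1/2T$ and split the integral into unit intervals. Use the subadditivity of the power
$\mu T$, and factor out $e^{\mu S(k)}$ on $[k,k+1]$. The Cauchy--Schwarz and Jensen inequalities give
\begin{equation}
e^{\mu(e_{t}+\overline F)}\le C_{T}\sum_{k\in\mathbb Z}
\exp\Bigl\{2\chi_{+}\mu^{2}|k|-\frac{\mu(|k|-1)^{2}}{2t}\Bigr\}\le C_{T}\,t^{2/3}.
\end{equation}
Hence $e_{t}\le-\overline F+C_{T}t^{1/3}\ln t$. With (\ref{ejs}) and (\ref{back}), this completes the proof of
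Theorem 1.

\section{Zero temperature limit}

Both ends are pinned again. The bounds (\ref{upT}) and (\ref{lowT}) degenerate as $T\to0$, and we first
replace them. Put
\[
L=\ln t,\qquad \rho=28\sqrt L,\qquad \bar\chi=\chi_{+}(T_{t}),\qquad \underline\chi=\chi_{-}(T_{t}).
\]
For the weights (\ref{weights}) with $\lambda\le\lambda_{0}$, we will show that
\begin{equation}
\label{U}
J_{s}\le C\bar\chi\,\bigl[\Pp(\hat r_{s}\le\rho)+t^{-17}\bigr].
\end{equation}
The proof applies equally to polymers shorter than $t$, with the same $\bar\chi$, $\rho$ and error term.
For weights that satisfy (\ref{lowcond}) and $|\lambda_{a}|\le\lambda_{0}$, we will show that
\begin{equation}
\label{L}
J\ge c\,\underline\chi\qquad\text{for }7\le x\le\lambda_{0}\underline\chi\,t/2 .
\end{equation}

If $T\ge L^{-2}$, these estimates follow from (\ref{upT}) and (\ref{lowT}). Suppose then that $T<L^{-2}$.
In this case $\bar\chi$ is of order $L^{2}$ and $\underline\chi$ is of order $1/L$. All the weights in question have
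$|\lambda_{a}|+|\lambda_{b}|\le1$. By (iii) they satisfy $E_{I}G^{2}\le e^{2m}(E_{I}G)^{2}$, and the
Cauchy--Schwarz inequality gives
\begin{equation}
\label{conc}
\Pp\bigl(|f-E_{I}f|>y\bigr)\le2e^{m-y^{2}/4m}.
\end{equation}
The temperature does not appear in this bound.

\medskip
{\bf Upper bound on the impulse.}
We show that two replicas cannot interact for a long time without meeting. Fix a time $v$ and a number
$m\ge1$, and let $I=[v-3m,v]\cap[0,t]$. Put
\[
Y=h_{a}-E_{I}h_{a},\qquad K=C(\sqrt{mL}+m).
\]
By (\ref{conc}), $C$ can be chosen so that $K\ge1$ and $\Pp(|Y|>K)\le t^{-20}$. Consider
\begin{equation}
\nu(\tau)=\E\Bigl[\bigl(3+\tanh(Y/K)\bigr)\langle U(r_{v})\,r_{\tau}\rangle\Bigr].
\end{equation}
Since $n_{v}$ is nondecreasing, $0\le\nu(\tau)\le4n_{v}(\tau)\le4j_{v}$.

For $\tau\in I$, the integration by parts involves only the potential in $I$, so $E_{I}h_{a}$ acts as a
constant. The new factor raises $\lambda_{a}$ by at most $1/2$. Thus (\ref{key}) holds on $I$ with an attractive
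weight. Keeping only the term in which the new factor is differentiated, we get
\begin{equation}
\nu''(\tau)\ge\frac1K\,\E\bigl[\cosh^{-2}(Y/K)\,\langle U(\hat r_{v})g(\hat r_{\tau})\rangle\bigr],\qquad\tau\in I .
\end{equation}
A convex function with values in $[0,4j_{v}]$ has $|\nu'|\le4j_{v}/m$ on the middle third of $[v-3m,v]$.
If $I$ is cut off at time $0$ the same bound holds, because then $\nu(0)=0$ and $\nu'\ge0$. Hence, with the
integral restricted to $\tau\ge0$,
\begin{equation}
\label{lag}
\int_{v-2m}^{v-m}d\tau\;\E\langle U(\hat r_{v})g(\hat r_{\tau})\rangle\le C\,\frac Km\,j_{v}+m\,t^{-20}.
\end{equation}

Let $\hat J=\int_{s}^{t}g(\hat r_{v})\,dv$, so that $J_{s}=\E\langle\hat J\rangle$. For $r\ge0$ we have
\begin{equation}
\label{gU}
g(r)\le\frac{\rho}{4}\,U(r)+t^{-20}.
\end{equation}
Write $\hat J^{2}$ as a double integral. For time differences below $1$, use $g\le1$. For larger differences,
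use (\ref{gU}) and sum (\ref{lag}) over $m=1,2,4,\ldots\le t$. The sum of the ratios $K/m$ is at most $CL$, so
\begin{equation}
\E\langle\hat J^{2}\rangle\le C_{1}L^{3/2}J_{s}+t^{-17}
\end{equation}
with a numerical constant $C_{1}\ge1$. The event $\hat J>4C_{1}L^{3/2}$ therefore contributes at most
$J_{s}/4+t^{-17}$ to $J_{s}$. By (\ref{gU}) and $n_{v}(s)\le j_{v}$, the event $\hat r_{s}>\rho$ contributes at most
\[
\frac14\int_{s}^{t}n_{v}(s)\,dv+t^{-19}\le\frac14J_{s}+t^{-19}.
\]
The remaining contribution is at most $4C_{1}L^{3/2}\,\Pp(\hat r_{s}\le\rho)$. This proves (\ref{U}).

\medskip
{\bf Lower bound on the impulse.}
We now show that the replicas cannot cross the range of the force too quickly. Put $\epsilon=1/(64L)$.
Take three consecutive times, separated by steps $\Delta_{1},\Delta_{2}\in[\epsilon,2\epsilon]$, and let $I$ be the
interval they span. Let $D(\phi)$ be the deviation of a path from its chord at the middle time. Then
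$D=\int\dot\eta\,d\phi$, where $\eta$ is the tent function on $I$ with its peak at the middle time and height
\[
\kappa=\frac{\Delta_{1}\Delta_{2}}{\Delta_{1}+\Delta_{2}}=\int\dot\eta^{2}\,d\tau\le\epsilon .
\]

For either polymer $i=a,b$, put $f_{k}=h_{i}+T\ln\langle e^{kD/T}\rangle$. Shifting the path by $k\eta$ and using
(i), we find $E_{I}f_{k}=E_{I}f_{0}+k^{2}\kappa/2$. Take $k=1/(2\kappa)$. By (\ref{conc}), both $f_{k}$ and $f_{0}$
are within $2L$ of their $E_{I}$-averages, except with probability at most $t^{-4}$. In that case
\begin{equation}
\langle{\bf 1}(D>1/2)\rangle\le e^{(f_{k}-f_{0}-k/2)/T}\le e^{(4L-1/(8\kappa))/T}\le t^{-4}.
\end{equation}
The same holds for $-D$. Thus $\Pp(|D(r)|>1)\le Ct^{-4}$.

Exchanging the polymers below their first meeting turns $r$ into a process $r^{*}$ with the same law, and
$\hat r=(r+r^{*})/2$. Hence also $\Pp(|D(\hat r)|>1)\le Ct^{-4}$.

For $\alpha\in[0,\epsilon]$, form a grid from $0$, $t$, and the points $s_{l}=\alpha+l\epsilon\le t-\epsilon$ with
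$l\ge1$. By (\ref{lowcond}) and $x\le t$, we have $\Pp(\hat r_{s_{1}}>1)\le4\epsilon$. So, with probability at least
$1/2$, we have $\hat r_{s_{1}}\le1$ and $|D(\hat r)|\le1$ for all consecutive triples of the grid.

On this event consider the lowest grid point at which $\hat r>1$. In the triple that ends at this point,
it has weight at least $1/3$ in the chord. Since $\hat r\ge0$, its value is at most $6$. It is not the end
point, where $\hat r_{t}=x\ge7$. Therefore $\sum_{l}j_{s_{l}}\ge g(6)/2$. Integration over $\alpha$ gives
$J\ge\epsilon\,g(6)/2$, which is (\ref{L}).

\medskip
{\bf Transverse displacements.}
From here on $T>0$ is arbitrary. By (\ref{incr}) and (\ref{U}), for polymers of any length up to $t$,
\begin{equation}
\label{incr0}
\overline{e^{\lambda[A(y)-A(0)]}}\le e^{C\bar\chi\lambda^{2}|y|},\qquad|\lambda|\le\lambda_{0}.
\end{equation}
The density ratio $\ell$ is nondecreasing and has thermal mean one. Thus
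$\langle{\bf 1}(\phi^{a}_{s}>y)\rangle\le1/\ell(y)$. Choosing $x=y>0$, we obtain
\begin{equation}
\langle{\bf 1}(\phi^{a}_{s}>y)\rangle\le
\frac{Z(s,y;t,0)}{Z(s,y;t,y)}\,\frac{Z(0,0;t,y)}{Z(0,0;t,0)}
\le\exp\Bigl\{\frac1T\Bigl[\delta_{1}+\delta_{2}-\frac{y^{2}}{2(t-s)}\Bigr]\Bigr\},
\end{equation}
where $\delta_{1}$ and $\delta_{2}$ are increments of the type (\ref{incr0}).

The left side is at most one, so the right side may be raised to the power $\mu T$, where
$0<\mu\le\lambda_{0}/2$. Average using the Cauchy--Schwarz inequality, and optimize over $\mu$. By time reversal,
$t-s$ may be replaced by $s$. The result is
\begin{equation}
\label{trans}
\overline{\langle{\bf 1}(|\phi^{a}_{s}|>y)\rangle}\le2e^{-c\psi_{s}(y)},\qquad
\psi_{s}(y)=\min\bigl\{(y/a_{s})^{3},(y/b_{s})^{2}\bigr\},
\end{equation}
with $a_{s}=(\bar\chi s^{2})^{1/3}$ and $b_{s}=(s/\lambda_{0})^{1/2}$. By (i), the same bound holds for
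$\phi^{b}_{s}-xs/t$.

\medskip
{\bf Upper bound on $\M$.}
Take $G=e^{\lambda h_{a}}$ with $0<\lambda\le\lambda_{0}$. This weight does not depend on $x$. Its relative entropy is
$\lambda\M'-\M$, which is at most $\Sigma=\lambda\M'(\lambda)$. We estimate the integral in (\ref{sumrule}), writing
$y=xs/t$.

First consider $x\ge t^{10}$. The times $s\le x^{-2/3}$ contribute at most $x^{-4/3}$ to $\tilde J$. At later
times $y\ge x^{1/5}\ge t^{2}$ and $\psi_{s}(y)\ge y$. By (iii), $\overline{G^{2}}\le e^{2t}\,\overline G^{\,2}$. The
Cauchy--Schwarz inequality and (\ref{trans}) then give
\[
j_{s}\le\Pp(r_{s}\le y/3)+g(y/3)\le Ce^{t-cy}.
\]
So the whole range $x\ge t^{10}$ contributes at most $Ct^{-3}$.

For $x\le t^{10}$ we use (\ref{U}). Its error term and the times $s\le t^{-10}$ together contribute at most
$C\bar\chi$. For the main term, the exchange symmetry gives $\Pp(\hat r_{s}\le\rho)\le2\,\Pp(r_{s}\le\rho)$.
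If $r_{s}\le\rho$ and $y\ge3\rho$, one of the polymers deviates from its chord by at least $y/3$. Hence
\begin{equation}
\int_{0}^{\infty}dx\;\Pp(\hat r_{s}\le\rho)\le\frac{2t}{s}\,(3\rho+\E Q_{s}),\qquad
Q_{s}=\int_{0}^{\infty}dy\,\bigl\langle{\bf 1}(\phi^{a}_{s}\ge y/3)+{\bf 1}(\phi^{b}_{s}\le2y/3)\bigr\rangle .
\end{equation}

The integrand of $Q_{s}$ is at most $2$. Thus $Q_{s}>3q$ requires the part with $y>q$ to exceed $q$.
By (\ref{trans}) and Markov's inequality, this has unweighted probability at most $Ce^{-c\psi_{s}(q)}$.
Consequently $\overline{e^{c\psi_{s}(Q_{s})}}\le2$ for small $c$. The entropy inequality now gives
$\E\psi_{s}(Q_{s})\le C(1+\Sigma)$, and Jensen's inequality gives
\begin{equation}
\E Q_{s}\le Ca_{s}(1+\Sigma)^{1/3}+Cb_{s}(1+\Sigma)^{1/2}.
\end{equation}
Integrating over $s$ in $\tilde J=t^{-1}\int J_{s}\,ds$, we obtain from (\ref{sumrule}) the closed inequality
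\begin{equation}
\label{closed}
\Sigma\le C\lambda^{2}\bar\chi\,\bigl[L^{3/2}+a_{t}(1+\Sigma)^{1/3}+b_{t}(1+\Sigma)^{1/2}\bigr].
\end{equation}

The assumption $t\ge C\max\{1,T^{5}\}$ ensures that $L^{3/2}$ and $b_{t}$ are at most $Ca_{t}$. With
$z=\lambda\sigma_{+}$ we have $\lambda^{2}\bar\chi a_{t}=z^{2}$ and $\lambda^{2}\bar\chi b_{t}\le z^{3/2}$. Thus
\[
\Sigma\le Cz^{2}(1+\Sigma)^{1/3}+C\min\{z^{2},z^{3/2}\}\,(1+\Sigma)^{1/2},
\]
which implies $\Sigma\le C(z^{2}+z^{3})$. Since $\M\le\Sigma$ by convexity, this proves (\ref{thm2a}).
The limit $\lambda\to0$ gives the upper bound in (\ref{thm2c}).

\medskip
{\bf Lower bounds.}
Let $G(h_{a})$ be increasing, and suppose that (\ref{L}) applies to the weight $G'$. Suppose also that
$\lambda_{G}\le\lambda_{0}$ and $\lambda_{G}\underline\chi t\ge C$. Then (\ref{sumrule}) gives
\begin{equation}
\label{lowG}
\frac{\overline{G\,\xi}}{\overline G}\ge\lambda_{G}\int_{7}^{c\lambda_{G}\underline\chi t}dx\,
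\Bigl(c\underline\chi-\frac{x}{\lambda_{G}t}\Bigr)\ge c_{1}\lambda_{G}^{2}\sigma_{-}^{3},
\end{equation}
with a numerical constant $c_{1}>0$. The condition $\lambda_{G}\underline\chi t\ge C$ holds whenever
$\lambda_{G}\ge1/(6\sigma_{-})$, because $\underline\chi t/\sigma_{-}=(\underline\chi t^{2})^{1/3}$ is large.
For exponential $G$, (\ref{lowG}) bounds $\M'$ from below. Together with
$\M(\lambda)\ge\frac{\lambda}{2}\M'(\lambda/2)$, this proves (\ref{thm2b}).

For the variance, put $K=\gamma\sigma_{-}$ with a small numerical $\gamma$. By the assumption on $t$ we may take
$K\ge2/\lambda_{0}$. Suppose that $\overline{\xi^{2}}\le K^{2}/2$, and choose $G=2+\tanh(\xi/K)$.

The weight $KG'=\cosh^{-2}(\xi/K)$ is at most $1$, and its mean is at least $1-\overline{\xi^{2}}/K^{2}\ge1/2$.
Its logarithmic derivative is at most $2/K\le\lambda_{0}$ in absolute value. Since
$\overline{\langle\hat r_{s}\rangle}=xs/t$, it satisfies (\ref{lowcond}). Also $1/(6K)\le\lambda_{G}\le1/K$.
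The left side of (\ref{lowG}) is at most $K$, so $K^{3}\ge c_{1}\sigma_{-}^{3}/36$. This is false for small $\gamma$,
which proves the lower bound in (\ref{thm2c}).

\medskip
{\bf The tail and the limit $T\to0$.}
The upper bound in (\ref{thm2d}) follows from ${\rm Prob}(\xi\ge y)\le e^{\M(\lambda)-\lambda y}$ and
(\ref{thm2a}), with $\lambda\sigma_{+}=c\,(y/\sigma_{+})^{1/2}$.

For the lower bound choose $\lambda\sigma_{-}=C(y/\sigma_{-})^{1/2}$, with $C$ so large that (\ref{thm2b}) gives
$\M(\lambda)\ge\lambda y+\ln2$. In the stated range of $y$ we have $2\lambda\le\lambda_{0}$. The Paley--Zygmund
inequality yields
\begin{equation}
{\rm Prob}(\xi\ge y)\ge{\rm Prob}\Bigl(e^{\lambda\xi}\ge\tfrac12\,\overline{e^{\lambda\xi}}\Bigr)
\ge\tfrac14\,e^{-\M(2\lambda)},
\end{equation}
and it remains to apply (\ref{thm2a}).

None of the constants in this section depends on $T$. At fixed $t$ the free energy tends to the ground state
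energy as $T\to0$, by the usual vanishing viscosity limit. By (iii), the exponential moments of $\xi$ are
bounded uniformly in $T$. Hence (\ref{thm2a})--(\ref{thm2c}) pass to the limit, and (\ref{thm2d}) follows from
them as above. Theorem 2 is proved.

\section{Discussion}

The results bear on the scenario of \cite{dotsenko,kd} in three ways.

{\bf First}. The scaling variable $Nt^{1/3}$, which was taken there from the solvable model, now follows at the
level of two-sided bounds. So does the tail exponent $3/2$. Both come from the fact that two replicas exchange
a finite, nonzero impulse before they meet, however long the polymer is.

{\bf Second}. The $\delta$-correlated model bounds the correlated one at all temperatures. The inequalities
(\ref{thm1}) and (\ref{incrT}) hold with its exact constants, and the coefficient of $N^{3}$ approaches Kardar's
value with a relative error $O\bigl((T_{*}/T)^{3/2}\bigr)$.

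{\bf Third}. Below $T_{*}$ the cubic law holds for $N\le T/2T_{*}$. This is the order of the block size in the
replica symmetry breaking ansatz. Up to logarithms the range cannot be enlarged, since (iii) gives
$\M\le\lambda^{2}t/2$. The ansatz itself is neither used nor proved here.

Several questions remain open. We have not identified the limiting distribution of $\xi$, which is expected to
be the Tracy--Widom law. We have not treated $N<0$, which governs the right tail of $F$. Finally, the saturation
(\ref{sat}) is established only up to logarithms. They arise because the atypical events in (\ref{conc}) are
excluded along the whole polymer. To remove them one would have to show that such events remain rare near the
point where two replicas merge.

\end{document}
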